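\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}

\begin{document}

\title{\LARGE\bf On the Approximability of Maximum Planar Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A basic step in drawing a non-planar graph, or in covering it by planar layers,
is to find a planar subgraph with as many edges as possible. The best
approximation ratio known for this problem has been $4/9$ since 1996. For graphs
with edge weights it has been $25/72$, only slightly more than the ratio $1/3$
of a spanning tree.

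We first give, for every $\eps>0$, a deterministic polynomial-time
$(1/2-\eps)$-approximation for arbitrary nonnegative weights. We then show that
the unweighted problem can be approximated within $61/120-\eps$, which is more
than one half. Both algorithms are local searches that insert arbitrary small
planar pieces, where earlier algorithms insert triangles. As a consequence, the
fractional thickness of a graph can be approximated within a factor of $2+\eps$.
\end{abstract}

\section{Introduction}

A non-planar graph can be made planar by deleting edges, by splitting vertices,
or by distributing its edges over several layers~\cite{Liebers}. This paper is
about the optimization problem that these approaches have in common: how much of
a graph fits into one planar layer? Let $G=(V,E)$ be a simple graph with $n$
vertices and nonnegative rational edge weights~$w$. We write $w(H)$ for the total
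edge weight of a subgraph~$H$, and $\opt(G)$ for the largest weight of a planar
subgraph. An \emph{$\alpha$-approximation} is a polynomial-time algorithm that
returns a planar subgraph of weight at least $\alpha\cdot\opt(G)$. When all
weights are~$1$, this is the \emph{maximum planar subgraph} problem.

Large planar subgraphs are central in graph drawing, where the planarization
method draws such a subgraph first and inserts the other edges afterwards. They
also underlie the covering parameters of planarity. The \emph{thickness} of $G$
is the least number of planar subgraphs that cover its edges. A graph is
\emph{$k$-splittable} if it becomes planar when each vertex is replaced by at
most $k$ copies that share its edges, and the least such $k$ is its \emph{planar
split thickness}. Eppstein et al.~\cite{Split} approximate the planar split
thickness within a factor of~$3$ by covering $G$ with pseudoforests. The factor
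$3$ appears because a layer of this kind has at most $n$ edges, while a planar
layer may have $3n-6$. This raises the question of how much denser a layer we can
find efficiently.

\subsection{Related Work}

The maximum planar subgraph problem is NP-hard~\cite{LiuGeldmacher}. Every planar
graph is a union of three forests~\cite{NashWilliams}, so a heaviest spanning
forest is a $1/3$-approximation. C\u{a}linescu, Fernandes, Finkler and
Karloff~\cite{CFFK} obtained the ratio $4/9$ for unweighted graphs. They use
matroid parity to compute a largest \emph{triangular cactus}, that is, a subgraph
whose blocks are triangles or single edges. They also proved that the problem is
Max SNP-hard. For weighted graphs, C\u{a}linescu, Fernandes, Karloff and
Zelikovsky~\cite{CFKZ} obtained $1/3+1/72=25/72$, again with cacti. To our
knowledge, neither ratio has been improved since.

The ratio $4/9$ is tight for cacti~\cite{CFFK}. Chalermsook and Schmid~\cite{CS}
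gave a greedy algorithm with ratio $13/33$, and Chalermsook, Schmid and
Uniyal~\cite{CSU} showed that a local search over cacti attains~$4/9$. Chimani,
Hedtke and Wiedera~\cite{CHW} proved limits for several greedy strategies.

We rely on several known ideas. Guiding a local search by a potential that
differs from the objective is called \emph{non-oblivious} local
search~\cite{KMSV,FW}. Exchanges of bounded size are used for matroid
intersection in~\cite{LSV}. Subgraphs of the form $K_{2,j}$, which we call books,
play a similar role in the series-parallel subgraph algorithm of C\u{a}linescu,
Fernandes, Kaul and Zelikovsky~\cite{SP}. Our analysis uses the planar separator
theorem of Lipton and Tarjan~\cite{LT}, a theorem of Dvo\v{r}\'ak and
Sereni~\cite{DS} on treedepth, and the standard fact that few disjoint connected
parts of a planar graph can have three common neighbors.

\subsection{Our Contribution}

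We give a $(1/2-\eps)$-approximation for weighted graphs
(Theorem~\ref{thm:weighted}) and a $(61/120-\eps)$-approximation for unweighted
graphs (Theorem~\ref{thm:unweighted}). Both are deterministic. Their running time
is polynomial for fixed~$\eps$, with an exponent that grows rapidly with~$1/\eps$.

The idea is as follows. Apart from a small fraction of its weight, every planar
graph consists of pieces of bounded size, each attached to at most two vertices
of earlier pieces. We keep only the heavier of the two attachments. Such a piece
can be inserted into the current solution after its vertices have been taken out
of the pieces that they belong to. If we try this for all pieces of an optimum,
then an edge inside a current piece is destroyed twice, and an attachment edge
only once. A potential that gives half weight to the inside edges balances these
effects. To get past one half, we also recover some of the second attachments.

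Section~\ref{sec:clusters} decomposes planar graphs into pieces.
Sections~\ref{sec:weighted} and~\ref{sec:unweighted} treat weighted and
unweighted graphs, respectively. Section~\ref{sec:more} gives consequences for
thickness and for other graph classes, and Section~\ref{sec:conclusion} lists
open problems.

\section{Clusterings of Planar Graphs}
\label{sec:clusters}

In this section, we define the solutions that our local search maintains, and we
show that every planar graph contains a good one. Throughout the paper, $q\ge2$
is an integer that controls the accuracy.

\subsection{Clusters and Loops}

A \emph{cluster} of $G$ consists of a nonempty set of vertices, called its
\emph{members}, at most one further vertex, called its \emph{root}, and a planar
subgraph of $G$ on these vertices. The edges of this subgraph that are incident
to the root are the \emph{root edges} of the cluster. Its other edges are
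\emph{inner edges}. A \emph{clustering} is a family of clusters in which every
vertex of $G$ is a member exactly once. A vertex may be the root of any number of
clusters.

For a family $\CC$ of clusters, let $\rho(\CC)$ and $\iota(\CC)$ be the total
weight of its root edges and of its inner edges. Its \emph{weight} and its
\emph{potential} are
\[
  w(\CC)=\rho(\CC)+\iota(\CC)
  \qquad\text{and}\qquad
  \Phi(\CC)=\rho(\CC)+\tfrac12\,\iota(\CC).
\]

The \emph{parent} $\pi(v)$ of a vertex $v$ is the root of the cluster in which
$v$ is a member. It is undefined if that cluster has no root. A \emph{loop} is a
cycle of the partial map~$\pi$. A clustering is \emph{$q$-safe} if every loop has
more than $q$ vertices. In a $q$-safe clustering no edge belongs to two clusters,
since such an edge would give a loop with two vertices. If there are no loops at
all, then the clusters form a rooted forest, in which the \emph{parent cluster}
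of $C$ is the cluster that has the root of $C$ as a member. The \emph{height} of
the clustering is then the number of levels of this forest.

\begin{lemma}\label{lem:planar}
From a $q$-safe clustering $\CC$ one can compute in polynomial time a planar
subgraph of $G$ of weight at least $(1-1/q)\,w(\CC)$.
\end{lemma}

\begin{proof}
The map $\pi$ is injective on the set of vertices that lie on loops, and all
members of a cluster have the same parent. Hence, distinct vertices on loops are
members of distinct clusters. On each loop, choose the cluster whose root edges
are lightest, and remove its root and its root edges. This destroys all loops and
costs at most $\rho(\CC)/q$.

Now order the clusters so that each comes after its parent cluster. Each cluster
shares at most one vertex, its root, with the union of the earlier ones. Gluing
two planar graphs at one vertex gives a planar graph, so the union of all
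clusters is planar.
\end{proof}

\subsection{Clusterings of Large Potential}

An \emph{elimination forest} of a graph is obtained by choosing a top vertex in
each component, deleting it, and recursing on the components that remain. Every
edge joins a vertex to one of its ancestors. The set $T_v$ that consists of $v$
and its descendants induces a connected subgraph. The least number of levels of
such a forest is the \emph{treedepth} of the graph.

\begin{proposition}[Dvo\v{r}\'ak and Sereni~\cite{DS}]\label{prop:ds}
For every $q$ there is a number $d=O(q^3\log q)$ with the following property.
Every planar graph $H$ has a random vertex set $X$ such that each vertex belongs
to $X$ with probability at most~$1/q$, and $H-X$ always has treedepth at
most~$d$.
\end{proposition}

We fix such an integer $d\ge2$.

\begin{lemma}\label{lem:structure}
The graph $G$ has a clustering $\CC^*$ without loops, of height at most~$d$, with
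at most $d^{3d}$ members in each cluster, and with
\[
  \Phi(\CC^*)\ \ge\ \Bigl(\frac12-\frac1q\Bigr)\,\opt(G).
\]
\end{lemma}

\begin{proof}
Let $H$ be a spanning planar subgraph of weight $\opt(G)$, and choose $X$ as in
Proposition~\ref{prop:ds}. Let $H'$ arise from $H$ by deleting all edges incident
to~$X$. Each edge survives with probability at least $1-2/q$, so we can fix an
outcome with $w(H')\ge(1-2/q)\opt(G)$. Take an elimination forest of $H'$ with at
most $d$ levels.

Let $N(v)$ be the set of vertices outside $T_v$ that have a neighbor in $T_v$
in~$H'$. All of them are ancestors of~$v$. We call $v$ \emph{narrow} if
$|N(v)|\le2$, and \emph{wide} otherwise. The top vertices are narrow. If $v$ is a
child of~$u$, then $N(v)$ is contained in the set of $u$ and its ancestors, which
has at most $d$ elements. No three of these elements lie in $N(v)$ for three
different children~$v$, because contracting the three sets $T_v$ would produce a
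$K_{3,3}$ minor. Thus, every vertex has at most $2\binom d3\le d^3$ wide
children.

For a narrow vertex~$v$, let $U_v$ consist of $v$ and all vertices that can be
reached from $v$ by repeatedly descending to a wide child. The sets $U_v$
partition~$V$, and each has at most $d\cdot d^{3(d-1)}\le d^{3d}$ elements. Assign
every edge of $H'$ to the set $U_v$ that contains its lower end. If the upper end
lies in~$T_v$, then it lies on the tree path from $v$ to the lower end, and hence
in~$U_v$. Otherwise it lies in~$N(v)$.

We turn $U_v$ into a cluster. Its inner edges are the edges of $H'[U_v]$. If
$N(v)$ is nonempty, then its root is a vertex of $N(v)$ whose edges to $U_v$ have
the largest total weight, and these are its root edges. The cluster is a subgraph
of~$H$, so it is planar. Since $|N(v)|\le2$, its potential is at least half of
the weight assigned to~$U_v$. Summing over all clusters gives
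$\Phi(\CC^*)\ge w(H')/2$. Finally, the root of each cluster is a proper ancestor
of all its members, so there are no loops and the height is at most~$d$.
\end{proof}

\section{Approximation for Weighted Graphs}
\label{sec:weighted}

In this section, we show that a local search finds a clustering whose
\emph{weight} is almost as large as the \emph{potential} of~$\CC^*$.

\subsection{The Local Search}

Put $t=d^{3d}$ and $s=dt(tq)^d$. A \emph{move} is a family $\DD$ of clusters
whose member sets are disjoint and have at most $s$ vertices in total. Let $A$ be
the union of these member sets. To apply the move to a clustering~$\CC$, we first
remove each vertex of $A$, together with its edges, from the cluster in which it
is a member. The vertex remains the root of all clusters that are rooted at it.
We then discard the clusters that have no members left, and add the clusters
of~$\DD$. The move is \emph{admissible} if the result is $q$-safe.

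Let $W\le\opt(G)$ be the largest edge weight, which we may assume to be positive,
and put $\delta=W/(qn)$. The algorithm starts with the clustering in which every
vertex forms a cluster without a root. As long as some admissible move raises
$\Phi$ by more than~$\delta$, it applies that move. At the end it returns the
subgraph given by Lemma~\ref{lem:planar}.

There are $n^{O(s)}$ moves to try in each round. The potential never exceeds
$|E|\,W$, so there are at most $qn|E|$ rounds. Thus, the running time is
polynomial for fixed~$q$.

\subsection{Analysis}

Let $\CC$ be the final clustering, and let $\pi$ be its parent map. For a
vertex~$v$, consider the cluster of $\CC$ in which $v$ is a member. Let $c(v)$ be
the weight of its root edge at~$v$, if there is one, plus half the weight of its
inner edges at~$v$. We write $c(A)=\sum_{v\in A}c(v)$. A root edge is incident to
one member of its cluster, and an inner edge to two. Therefore,
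\begin{equation}\label{eq:total}
  c(V)=w(\CC).
\end{equation}
A move $\DD$ with member set $A$ raises the potential by at least
$\Phi(\DD)-c(A)$. Hence, every admissible move satisfies
\begin{equation}\label{eq:local}
  \Phi(\DD)\le c(A)+\delta.
\end{equation}

We want to sum this inequality over the clusters of~$\CC^*$. Inserting a single
cluster may create a short loop, so we insert them in groups.

\begin{lemma}\label{lem:groups}
The clustering $\CC^*$ can be partitioned into moves that are admissible
for~$\CC$.
\end{lemma}

\begin{proof}
For $C\in\CC^*$, let $T(C)$ be the set of members of $C$ and of all its
descendant clusters in~$\CC^*$. We call $C$ \emph{tied} if it has a root $r$ and
$T(C)$ contains one of the vertices $\pi(r),\pi^2(r),\dots,\pi^q(r)$, as far as
these are defined. For clusters with the same root~$r$, the sets $T(C)$ are
disjoint, so at most $q$ of these clusters are tied. Consequently, each cluster
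has at most $tq$ tied child clusters.

Put every tied cluster into the same group as its parent cluster. Each group
$\DD$ is a subtree of the forest of~$\CC^*$, and its top cluster $C_0$ is not
tied. The group has at most $d$ levels, so its member set $A$ has at most $s$
vertices. Note that $A\subseteq T(C_0)$.

Suppose that applying $\DD$ to $\CC$ creates a loop with at most $q$ vertices.
Parents change only on~$A$, and $\CC$ is $q$-safe, so the loop contains a vertex
of~$A$. From there it follows the parents of $\CC^*$ up to a member of~$C_0$. In
particular, $C_0$ has a root~$r$, and the loop continues to $r\notin A$. From $r$
it follows $\pi$ until it first returns to~$A$, which takes fewer than $q$ steps.
Thus $\pi^j(r)\in T(C_0)$ for some $1\le j\le q$. This means that $C_0$ is tied,
a contradiction.
\end{proof}

Combining Lemmas~\ref{lem:planar}--\ref{lem:groups} gives our first main result.

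\begin{theorem}\label{thm:weighted}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm
that, given a graph $G$ with nonnegative edge weights, finds a planar subgraph of
weight at least $(1/2-\eps)\,\opt(G)$.
\end{theorem}

\begin{proof}
We may assume that $\eps<1/2$. Let $q=\lceil3/\eps\rceil$. The member sets of the
moves in Lemma~\ref{lem:groups} partition~$V$, so there are at most $n$ of these
moves. Summing~\eqref{eq:local} over them and using~\eqref{eq:total}, we get
$\Phi(\CC^*)\le w(\CC)+W/q$. By Lemma~\ref{lem:structure}, it follows that
$w(\CC)\ge(1/2-2/q)\opt(G)$. By Lemma~\ref{lem:planar}, the output has weight at
least
\[
  \Bigl(1-\frac1q\Bigr)\Bigl(\frac12-\frac2q\Bigr)\opt(G)
  \ \ge\ \Bigl(\frac12-\frac3q\Bigr)\opt(G).\qedhere
\]
\end{proof}

The constant $1/2$ is tight for this algorithm. In the planar graph $K_{2,n}$, a
clustering with at most $s$ members per cluster keeps both edges of only $O(s)$
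vertices of degree two.

\section{Beyond One Half for Unweighted Graphs}
\label{sec:unweighted}

In this section, all weights are~$1$. We refine the local search in two ways. We
count cycles instead of edges, and we allow copies of $K_{2,j}$ of unbounded
size.

The components of $G$ can be handled separately, and small ones by exhaustive
search. So we assume that $G$ is connected and that $n\ge q$. The \emph{cycle
rank} of a graph is the dimension of its cycle space over $\mathrm{GF}(2)$. By
adding edges between components, a planar subgraph of cycle rank $\gamma$ can be
extended to a spanning planar subgraph with $n-1+\gamma$ edges. All constants
hidden by the $O$-notation in this section are absolute.

\subsection{Hubs and Patches}

A \emph{patchwork of order $t$} in a planar graph $H$ consists of a spanning
subgraph $H'$ and an independent set $Z$ of~$H'$, whose vertices are called
\emph{hubs}. We require that every component of $H'-Z$, called a \emph{patch},
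has at most $t$ vertices and is adjacent in $H'$ to at most two hubs.

\begin{lemma}\label{lem:patchwork}
For every $q$ there are integers $t_1,\dots,t_q\ge q$ with the following
property. Every $n$-vertex planar graph $H$ has a patchwork of some order
$t\in\{t_1,\dots,t_q\}$ with at most $6n/t^3$ hubs, in which $H'$ misses only
$O(n/q)$ edges of~$H$.
\end{lemma}

\begin{proof}
By Lipton and Tarjan~\cite{LT}, there is an integer $\kappa$ such that, for
every~$t$, every planar graph with at most $n$ vertices has a set of at most
$\kappa n/\sqrt t$ vertices whose removal leaves components with at most $t$
vertices. Define $\Delta_1=1$, $t_i=(\kappa q\Delta_i)^2$ and
$\Delta_{i+1}=t_i^3$.

The degrees of $H$ sum to less than~$6n$. So for some $i\le q$, the degrees that
lie in the interval $(\Delta_i,\Delta_{i+1}]$ sum to at most $6n/q$. Delete all
edges at the vertices with these degrees. Put $t=t_i$, and let $Z$ be the set of
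vertices whose degree in $H$ exceeds~$t^3$. Then $|Z|\le6n/t^3$. Delete the at
most $3|Z|$ edges inside~$Z$.

Every vertex outside $Z$ now has degree at most~$\Delta_i$. Apply the separator
theorem to the graph outside~$Z$, and delete all edges at the separator. These
are at most $\Delta_i\kappa n/\sqrt t=n/q$ edges, and the components outside $Z$
now have at most $t$ vertices each.

Suppose that $j$ of these components are adjacent to three or more hubs.
Contracting them gives a bipartite planar graph, so $3j\le2(j+|Z|)$ and
$j\le2|Z|$. Each of them is incident to at most $t\Delta_i\le t^2$ edges. We
delete all these edges, which are at most $12n/t$ in total.
\end{proof}

Let $P$ be a patch with $|P|$ vertices, and let $m(P)$ be the number of edges of
$H'$ that have an end in~$P$. Planarity gives $m(P)\le3|P|$. A vertex of $P$ is
\emph{double} if it is adjacent in $H'$ to two hubs. Let $D(P)$ be the number of
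double vertices of~$P$.

A \emph{cycle family of $P$} is a linearly independent set $\KK$ of cycles
of~$H'$, all contained in the union of $P$ and at most one hub. This hub is the
same for the whole family. The \emph{value} of $\KK$ is
$\sum_{K\in\KK}1/|V(K)\cap V(P)|$.

\begin{lemma}\label{lem:faces}
Every patch $P$ has two cycle families whose average value $g(P)$ satisfies
\[
  |P|+g(P)\ \ge\ \frac{m(P)}2+\frac{|P|-D(P)}{12}.
\]
\end{lemma}

\begin{proof}
First assume that $P$ is adjacent to two hubs $u_1,u_2$. Let $Q$ be a plane
drawing of the subgraph of $H'$ induced by $P$, $u_1$ and~$u_2$. It is connected
and has $|P|+2$ vertices and $m(P)$ edges, so it has $m(P)-|P|$ faces. For a
face, let $\ell\ge3$ be the length of its boundary walk, and let $j$ be the
number of visits of this walk to hubs. Over all faces, the numbers $\ell$ sum to
$2m(P)$. The numbers $j$ sum to the number of edges at hubs, which is at most
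$|P|+D(P)$.

Call a face \emph{short} if $\ell\le4$ and $j\le1$. A short face is bounded by a
cycle. Indeed, a boundary walk of length at most $4$ fails to be a cycle only if
$Q$ is a path with three vertices, and in that case $j=2$. For $i=1,2$, let
$\KK_i$ consist of the boundaries of the short faces that avoid $u_{3-i}$. These
cycles are independent, because at least one face of $Q$ is omitted.

A short face contributes $y=1/\ell$ to $g(P)$ if $j=0$, and $y=1/(2\ell-2)$ if
$j=1$. For all other faces put $y=0$. We claim that every face satisfies
\begin{equation}\label{eq:face}
  y+\frac\ell4-1\ \ge\ \frac{\ell-2-j}{12}.
\end{equation}
For $\ell\ge5$ this holds because $\ell/4-1\ge(\ell-2)/12$. The hubs are not
adjacent, so the following table lists all other cases.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|ccccc}
$(\ell,j)$ & $(3,0)$ & $(3,1)$ & $(4,0)$ & $(4,1)$ & $(4,2)$\\ \hline
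left side  & $1/12$ & $0$ & $1/4$ & $1/6$  & $0$\\
right side & $1/12$ & $0$ & $1/6$ & $1/12$ & $0$
\end{tabular}
\end{center}
Now sum~\eqref{eq:face} over all faces. The left sides sum to
$g(P)+|P|-m(P)/2$, and the right sides sum to at least $(|P|-D(P))/12$.

If $P$ is adjacent to fewer than two hubs, then $D(P)=0$. Supply the missing hubs
as new vertices of degree one attached to~$P$. No cycle passes through them. This
adds at least one edge and creates at most one double vertex. The first case then
gives $|P|+g(P)\ge(m(P)+1)/2+(|P|-1)/12$, which is stronger than required.
\end{proof}

\subsection{The Local Search with Books}

The algorithm runs the following search for each $t\in\{t_1,\dots,t_q\}$ and
keeps the best result.

A \emph{marked cluster} is a cluster with at most $t$ members, together with a
linearly independent set of cycles of its subgraph, which we call \emph{marked}.
By planarity, a cluster has at most twice as many marked cycles as members. For a
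marked cycle~$K$, let $\mu(K)$ be the number of members of its cluster on~$K$.
When a member is removed from a cluster, the marked cycles through it are
discarded.

A \emph{book} consists of an ordered pair $(u,v)$ of distinct vertices, called
its \emph{spine}, and a set of common neighbors of $u$ and $v$ in~$G$, called its
\emph{pages}. We say that $u$ \emph{owns} the book. The spine need not be an edge
of~$G$.

A \emph{configuration} is a family of marked clusters and books with three
properties:
\begin{enumerate}
\item Every vertex is either a member of exactly one cluster or a page of exactly
one book, and not both.
\item Every vertex owns at most one book.
\item The parent map~$\pi$, which is undefined on pages, has no loop with at most
$q$ vertices.
\end{enumerate}
Any vertex may serve as a root or as an end of a spine. Let $z$ be the number of
marked cycles, $p$ the number of pages, and $h$ the number of books. Then
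$z+p\le2n$. The potential of the configuration is
\[
  \Psi=\sum_{K\text{ marked}}\frac1{\mu(K)}+\frac34\,p-t^2h.
\]

If $x$ is a page, put $c(x)=3/4$. Otherwise, let $c(x)$ be the sum of $1/\mu(K)$
over the marked cycles $K$ through $x$ in the cluster in which $x$ is a member.
Removing a set $A$ of vertices from their clusters and page sets lowers $\Psi$ by
at most $c(A)$. Let $b(u)$ be $3/4$ times the number of pages of the book owned
by~$u$, or $0$ if $u$ owns no book. Then
\begin{equation}\label{eq:sums}
  c(V)=z+\tfrac34\,p
  \qquad\text{and}\qquad
  \sum_{u\in V}b(u)=\tfrac34\,p.
\end{equation}

There are two kinds of moves. A \emph{cluster move} inserts one marked cluster,
after removing its members from their present clusters and page sets. It is
admissible if it preserves the third property. The \emph{book move} for a pair
$(u,v)$ first dissolves the book owned by~$u$, if there is one, and makes each of
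its pages a cluster without a root. It then creates a book with spine $(u,v)$.
Its pages are the common neighbors $x$ of $u$ and $v$ that had $c(x)<3/4$ before
the move, and they are removed from their present clusters. A book move creates
no loops, so it is always admissible.

The search starts with one rootless cluster per vertex and no books. It applies
admissible moves as long as one of them raises $\Psi$ by more than~$1/q$. We have
$0\le\Psi\le2n$ throughout, so the search takes polynomial time.

\begin{lemma}\label{lem:extract}
From the final configuration one can compute a planar subgraph of $G$ with cycle
rank at least $z+p-O(n/q)$.
\end{lemma}

\begin{proof}
Since $\Psi\ge0$, we have $h\le2n/t^2$. So the set $R$ of ends of spines has at
most $4n/t^2$ elements. Remove the vertices of $R$ from the clusters in which
they are members, and from all page sets. Each of them destroys at most $2t$
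marked cycles or one page, which is at most $8n/t$ in total. Next, on each loop
choose the cluster with the fewest marked cycles, and remove its root and all its
edges. As in Lemma~\ref{lem:planar}, this destroys all loops and at most $z/q$
marked cycles.

The spines form a multigraph on $R$ in which each vertex owns at most one edge.
Each of its components has at most one cycle, so it is planar. Replace every
spine $(u,v)$ by the paths $uxv$ through its pages~$x$. This gives a planar
subgraph of $G$ that contains no member of any cluster. We can now add the
clusters one at a time, parents first, each glued on at no more than one vertex.
The resulting graph is planar.

The books and clusters are pairwise edge-disjoint, so the cycle rank of their
union is at least the sum of their cycle ranks. A cluster contributes at least
its number of marked cycles, and a book at least its number of pages minus one.
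\end{proof}

\subsection{Analysis}

Let $H$ be a maximum planar subgraph of~$G$. Take the patchwork of $H$ from
Lemma~\ref{lem:patchwork}, and consider the final configuration for its
order~$t$. The sums below range over all patches.

\begin{lemma}\label{lem:compare}
We have\quad
$\displaystyle\frac9{10}\sum_Pg(P)+\frac3{40}\sum_PD(P)\ \le\ z+p+O(n/q)$.
\end{lemma}

\begin{proof}
Each of the two cycle families of a patch $P$ defines a marked cluster. Its
members are the vertices of~$P$, and its root is the hub of the family, if there
is one. Inserting this cluster is admissible unless it has a root $r$ and $P$
contains one of $\pi(r),\dots,\pi^q(r)$. The patches are disjoint, so each hub
$r$ causes this exception for at most $q$ patches. A family has value at
most~$2t$, so the exceptional families have total value $O(tq|Z|)=O(n/q)$. Every
other family has value at most $c(V(P))+1/q$, because the search has stopped. We
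average over the two families of each patch, sum over all patches, and obtain
\begin{equation}\label{eq:g}
  \sum_Pg(P)\ \le\ c(V)+O(n/q).
\end{equation}

Let $\Gamma$ be the simple graph on $Z$ in which two hubs are adjacent if some
patch is adjacent to both. It is a minor of $H$ and hence planar, so it has an
orientation with outdegrees at most~$3$~\cite{NashWilliams}. For an arc $(u,v)$,
let $Y$ be the set of double vertices of the patches adjacent to both $u$
and~$v$. The book move for $(u,v)$ takes exactly the common neighbors $x$ for
which $3/4-c(x)$ is positive. So it raises $\Psi$ by at least
$\sum_{x\in Y}(3/4-c(x))-b(u)-t^2$. Since the search has stopped,
\[
  \tfrac34\,|Y|\ \le\ c(Y)+b(u)+t^2+1/q.
\]
The sets $Y$ partition the double vertices, and there are at most
$3|Z|\le18n/t^3$ arcs. Summing over all arcs gives
\begin{equation}\label{eq:D}
  \frac34\sum_PD(P)\ \le\ c(V)+3\sum_{u\in V}b(u)+O(n/q).
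\end{equation}

Add $9/10$ times~\eqref{eq:g} to $1/10$ times~\eqref{eq:D}. By~\eqref{eq:sums},
the right side becomes $z+\frac{13}{10}\cdot\frac34\,p+O(n/q)$, which is at most
$z+p+O(n/q)$.
\end{proof}

We now have all the ingredients for our second main result.

\begin{theorem}\label{thm:unweighted}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm
that, given an unweighted graph~$G$, finds a planar subgraph with at least
$(61/120-\eps)\,\opt(G)$ edges. In particular, the maximum planar subgraph
problem has a $0.508$-approximation.
\end{theorem}

\begin{proof}
We extend the subgraph of Lemma~\ref{lem:extract} to a connected spanning planar
subgraph. It has at least $n+z+p-O(n/q)$ edges. Since $n\ge\sum_P|P|$,
Lemma~\ref{lem:compare} shows that this is at least
\[
  \sum_P\Bigl(|P|+\frac9{10}\,g(P)+\frac3{40}\,D(P)\Bigr)-O(n/q).
\]
By Lemma~\ref{lem:faces} and the bound $m(P)\le3|P|$, the term for $P$ is at
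least
\[
  \frac{|P|}{10}
  +\frac9{10}\Bigl(\frac{m(P)}2+\frac{|P|-D(P)}{12}\Bigr)
  +\frac3{40}\,D(P)
  \ =\ \frac7{40}\,|P|+\frac9{20}\,m(P)
  \ \ge\ \frac{61}{120}\,m(P).
\]
Every edge of $H'$ is incident to exactly one patch, so
$\sum_Pm(P)\ge\opt(G)-O(n/q)$ by Lemma~\ref{lem:patchwork}. Finally,
$\opt(G)\ge n-1$ because $G$ is connected. The theorem follows by choosing $q$ to
be a large enough multiple of~$1/\eps$.
\end{proof}

\section{Thickness and Other Graph Classes}
\label{sec:more}

In this section, we apply Theorem~\ref{thm:weighted} to drawings with several
layers, and we extend it to properties other than planarity.

\subsection{Several Planar Layers}

A \emph{fractional planar cover} assigns nonnegative coefficients to the planar
subgraphs of $G$ so that the subgraphs containing any given edge have total
coefficient at least~$1$. The least possible sum of all coefficients is the
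\emph{fractional thickness} $\theta_f(G)$. Forests approximate it within a factor
of~$3$.

\begin{corollary}
For every fixed $\eps>0$, a fractional planar cover of value at most
$(2+\eps)\,\theta_f(G)$ can be computed in polynomial time.
\end{corollary}

\begin{proof}
We use the ellipsoid method with approximate separation~\cite{Jansen}. The dual
program maximizes $\sum_ew_e$ subject to $w\ge0$ and $w(H)\le1$ for every planar
subgraph~$H$. Given~$w$, an $\alpha$-approximation either finds a violated
constraint or certifies that $\alpha w$ is feasible. The ellipsoid method
therefore produces polynomially many subgraphs whose constraints alone bound the
dual optimum by $\theta_f(G)/\alpha$. We solve the covering program restricted to
these subgraphs, with $\alpha$ close to~$1/2$.
\end{proof}

If only $k$ layers are available, then we may ask for the heaviest subgraph of
thickness at most~$k$. A heaviest union of $k$ forests gives the ratio~$1/3$.

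\begin{corollary}
The heaviest subgraph of thickness at most $k$ can be approximated within the
ratio $1-e^{-1/2}-\eps\approx0.393-\eps$, even if $k$ is part of the input.
\end{corollary}

\begin{proof}
Choose the layers one at a time, each by an $\alpha$-approximation on the edges
that are still uncovered. Suppose that the weight covered so far is $x$ less than
the optimum. Then some layer of the optimum contains uncovered weight at
least~$x/k$, so the next step reduces $x$ by at least $\alpha x/k$. After $k$
steps, $x$ is at most $e^{-\alpha}$ times the optimum.
\end{proof}

\subsection{Minor-Closed Classes}

Sections~\ref{sec:clusters} and~\ref{sec:weighted} use only a few properties of
planar graphs.

\begin{theorem}
Let $\mathcal G$ be a minor-closed class that is also closed under disjoint
unions and under gluing two graphs at one vertex. Suppose that
$K_{h+1,j}\notin\mathcal G$ for some $h\ge2$ and some~$j$. Then, for every fixed
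$\eps>0$, the heaviest subgraph in $\mathcal G$ can be approximated within the
ratio $1/h-\eps$.
\end{theorem}

\begin{proof}
We may assume that $K_2\in\mathcal G$. We require clusters to belong to
$\mathcal G$ instead of being planar. The proof of Lemma~\ref{lem:planar} is
unchanged.

Proposition~\ref{prop:ds} holds for $\mathcal G$ with a different bound~$d$. By
DeVos et al.~\cite{DeVos}, the vertices of a graph in $\mathcal G$ can be
partitioned into $2q$ parts such that deleting any one part leaves treewidth
bounded in terms of $q$ and~$\mathcal G$. We delete a random part. For graphs of
bounded treewidth, Dvo\v{r}\'ak and Sereni~\cite{DS} provide a random set that
contains each vertex with probability at most $1/(2q)$ and whose deletion leaves
bounded treedepth.

In Lemma~\ref{lem:structure}, we now call $v$ narrow if $|N(v)|\le h$. Every
vertex has at most $j\binom d{h+1}$ wide children, so the clusters have bounded
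size. The potential of a cluster is at least $1/h$ times the weight assigned to
it. With $t$ equal to the new size bound, the local search and its analysis apply
as before.
\end{proof}

For example, $K_{r-1,r-1}$ has a $K_r$ minor. So for $r\ge4$, the heaviest
$K_r$-minor-free subgraph can be approximated within $1/(r-2)-\eps$. Forests
guarantee only a ratio of order $1/(r\sqrt{\log r})$~\cite{Thomason}.

\section{Conclusion}
\label{sec:conclusion}

We have raised the approximation ratio for the maximum planar subgraph problem
from $4/9$ to more than $1/2$, and the ratio for its weighted version from
$25/72$ to $1/2-\eps$. We do not expect the constant $61/120$ to be optimal, and
the best possible ratio remains unknown. A first question is whether books can be
used to exceed $1/2$ for weighted graphs as well.

Our algorithms enumerate very large pieces and are not practical as they stand.
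It would be useful to know which ratios can be reached with pieces of five or six
vertices.

Finally, our factor $2+\eps$ applies to fractional covers. It does not by itself
give the same factor for thickness or for planar split thickness, where each edge
must be assigned to a single layer or to a single pair of copies. In the same
spirit, we ask whether the heaviest $k$-splittable subgraph can be approximated
within $1/2-\eps$ for every~$k$. Theorem~\ref{thm:weighted} is the case $k=1$.

\end{document}
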